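\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\title{Projective Quantization of Poisson Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tp}{\mathcal{T}_{\mathrm{poly}}}
\newcommand{\Dp}{\mathcal{D}_{\mathrm{poly}}}
\newcommand{\Cp}{\mathcal{C}_{\mathrm{poly}}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\TS}{\operatorname{TS}}
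\newcommand{\MC}{\operatorname{MC}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Linf}{\mathrm{L}_{\infty}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety with a Poisson bivector $\pi$. A deformation quantization of $\pi$ has a noncommutative homogeneous coordinate algebra when the powers of an ample line bundle lift to it. The first part of the paper proves that such a quantization exists if and only if $\pi$ pairs to zero with every global $2$-form. In that case all line bundles lift to a single quantization. In particular it is enough that $\pi$ vanish at one point.

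The second part proves that on every smooth proper variety the Poisson deformations and the associative deformations of the structure sheaf are in bijection, with no passage to gerbes. Neither result needs any vanishing of the cohomology of $\OO_X$.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a smooth connected projective variety over $\C$, and let $\pi \in \HH^0(X, \bw^2 \T_X)$ be a Poisson bivector. A {\em quantization} of $\pi$ is a sheaf $\A$ of flat, $\hbar$-adically complete, associative $\C[[\hbar]]$-algebras, with an isomorphism $\A/\hbar\A \cong \OO_X$, such that $\hbar^{-1}[-,-]$ induces the bracket of $\pi$. A {\em lift} of a line bundle $L$ is a locally free right $\A$-module $\MM$ of rank $1$ with $\MM/\hbar\MM \cong L$. We call $\A$ {\em projective} if all powers of some ample line bundle have lifts.

Projectivity is what turns a formal deformation into a noncommutative projective variety. The homomorphisms between the lifts form a noetherian $\Z$-algebra, in the sense of \cite{BP, VdB2}, whose components are finite free $\C[[\hbar]]$-modules. One can invert $\hbar$ in it and keep the Hilbert function; see Proposition \ref{prop:Z}.

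The global formality theorem \cite{Ko1, Ko2, Ye2, VdB1, CV} quantizes every $\pi$. The passage from formality to power series deformations uses the invariance of gauge classes of MC (Maurer-Cartan) elements in the pronilpotent case \cite{Ye1}. The output, however, is only a {\em twisted} deformation, that is, a stack of algebroids \cite{Ko2, Ye3, CH}. On the way from there to a projective quantization one meets an obstruction in $\HH^2(X, \OO_X)$, for every order in $\hbar$ and every power of the line bundle. The general constructions known to us assume that this group vanishes; see \cite{Ko2, DL}. At the other extreme, Kontsevich \cite{Ko2} noted that projective symplectic manifolds are beyond the reach of his construction. Our main theorem locates the boundary exactly.

\begin{thm} \label{thm:A}
Let $(X, \pi)$ be a smooth connected projective Poisson variety. The following conditions are equivalent.
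\begin{enumerate}
\item[(i)] $\langle \pi, \sigma \rangle = 0$ for every $\sigma \in \HH^0(X, \Omega^2_X)$.
\item[(ii)] There is a quantization of $\pi$ to which every line bundle on $X$ lifts.
\item[(iii)] There is a projective quantization of $\pi$.
\item[(iv)] There are a quantization of $\pi$ modulo $\hbar^2$, and an ample line bundle $L$, such that $L$ and $L^2$ both lift.
\end{enumerate}
\end{thm}

It reappears as Theorem \ref{thm:main}. Since $\langle \pi, \sigma \rangle$ is a constant function, condition (i) can be tested at a single point. Thus {\em every projective Poisson variety whose bivector has a zero admits a projective quantization}.

The substance is the implication (i) $\Rightarrow$ (ii), and its proof has three steps. A Lefschetz argument shows that contraction with $\pi$ is zero on Poisson homology (Section \ref{sec:hodge}). We then quantize the family $t\pi$, and deduce from formality for Hochschild chains that the homology of the total space has no $\hbar$-torsion. Finally, an obstruction $o$ to lifting a line bundle gives a torsion class with leading term $\dd o$. So $o$ is independent of $t$, and it vanishes at $t = 0$. The first step is modeled on Deligne's degeneration criterion \cite{De}. The last is a form of the semiregularity principle of Bloch \cite{Bl}, extended in \cite{BF, Pr}.

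When condition (i) fails, sheaves of algebras still suffice for quantization. Let $R$ be a {\em parameter algebra}, i.e.\ a complete noetherian local $\C$-algebra with residue field $\C$. An associative (resp.\ Poisson) $R$-deformation of $\OO_X$ is a sheaf of flat complete associative (resp.\ commutative Poisson) $R$-algebras reducing to $\OO_X$, where $\OO_X$ has the zero bracket.

\begin{thm} \label{thm:B}
Let $X$ be a smooth proper variety. There is a bijection, natural in the parameter algebra $R$, between the isomorphism classes of Poisson $R$-deformations of $\OO_X$ and those of associative $R$-deformations of $\OO_X$. It preserves first order brackets.
\end{thm}

This is part of Theorem \ref{thm:split}, which is a formality theorem for Hochschild cochains of positive arity. The bijection was known when $\HH^1(X, \OO_X)$ and $\HH^2(X, \OO_X)$ vanish \cite{Ye3}. For symplectic brackets, existence and classification are in \cite{NT, BK}. A sufficient condition for the existence of an untwisted quantization of a general bracket is in \cite{CH}. Our proof uses the action of closed forms on Poisson structures, an idea taken from \cite{SW, Ht, FM}.

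\section{Some Facts about Formality and Descent} \label{sec:facts}

Here $X$ is a smooth separated variety, with a fixed finite affine open covering $\{U_i\}$. For a nonempty set $I$ of indices let $U_I$ be the intersection, and let $\Omega(\Delta^I)$ be the algebra of polynomial forms on the simplex.

Let $\mathcal{F}$ be a presheaf of complexes on the affine open sets. Its {\em Thom-Sullivan complex} $\TS(\mathcal{F})$ consists of the families $x_I \in \Omega(\Delta^I) \otimes \mathcal{F}(U_I)$ that are compatible with restriction to faces. We write $D$ for the differential of $\Omega(\Delta^I)$, and $\TS^q$ for the part of degree $q$ in $\Omega(\Delta^I)$. Each functor $\TS^q$ is exact, and it is zero for large $q$. Integration is a quasi-isomorphism from $\TS(\mathcal{F})$ to the \v{C}ech complex. The functor $\TS$ preserves commutative DG algebras, DG Lie algebras and DG modules.

For a DG Lie algebra $\g$, let $\MC(\g)$ be the set of MC elements of $\hbar\g[[\hbar]]$. By \cite[Theorem 0.6]{Ye1}, an $\Linf$ quasi-isomorphism induces a bijection on gauge equivalence classes of MC elements, over any parameter algebra and with no boundedness assumption.

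Given $\om \in \MC(\g)$ and a DG $\g$-module $V$, let $V_\om$ be the complex $V[[\hbar]]$ with differential $\dd_\om := \dd + \om$. Gauge equivalent elements give isomorphic complexes. A map between such complexes that is a quasi-isomorphism modulo $\hbar$ is a quasi-isomorphism. The module $\HH(V_\om)$ has no $\hbar$-torsion if and only if $\HH(V_\om) \to \HH(V)$ is surjective.

Next let $(Y, \OO)$ be a ringed space over $\C$, and let $\LL$ be a Lie algebroid on it, locally free of finite constant rank. There are sheaves of DG Lie algebras $\Tp^\LL$ and $\Dp^\LL$, of polyvector fields and of polydifferential operators. An element of {\em arity} $p$, meaning one with $p$ arguments, has degree $p-1$. These algebras act by Lie derivatives on the sheaf $\Omega^\LL$ of forms (with zero differential) and on the sheaf $\Cp^\LL$ of polyjets, respectively. The normalized operators, which vanish when an argument is $1$, form a quasi-isomorphic subalgebra of $\Dp^\LL$.

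Taking jets is a map of DG $\Dp^\LL(U)$-modules from the ordinary Hochschild chains of the $\C$-algebra $\OO(U)$ to $\Cp^\LL(U)$. Its composition with the HKR map $\Cp^\LL \to \Omega^\LL$ is
\begin{equation} \label{eqn:hkr}
a_0 \otimes \cdots \otimes a_p \mapsto \tfrac{1}{p!}\, a_0\, \dd_\LL a_1 \cdots \dd_\LL a_p .
\end{equation}

We use the following global form of the formality theorems of Kontsevich \cite{Ko1} and Shoikhet \cite{Sh}.

\begin{thm}[{\cite{CV}, \cite[Section 6]{CRV}}] \label{thm:formality}
The pairs $(\Tp^\LL, \Omega^\LL)$ and $(\Dp^\LL, \Cp^\LL)$ are connected by a chain of $\Linf$ quasi-isomorphisms of sheaves of DG Lie algebras and DG modules. The chain induces the HKR isomorphisms on cohomology sheaves.
\end{thm}

We take derived global sections of this chain by applying the Thom-Sullivan construction to Godement resolutions. Our spaces are noetherian of finite dimension, so this operation preserves quasi-isomorphisms. It is compatible with multilinear operations and with restriction to open sets. For the four sheaves at the ends of the chain, which in our applications are acyclic on affine open sets, it is naturally quasi-isomorphic to $\TS$.

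The result is a bijection between gauge classes of MC elements on the two sides. It commutes with restriction to open sets and sends $0$ to $0$. Twisting the $\Linf$ morphisms shows that corresponding MC elements have quasi-isomorphic twisted complexes, both for the algebras and for the modules. Modulo $\hbar$ these are the quasi-isomorphisms of Theorem \ref{thm:formality}.

Finally we recall descent \cite{Hi}. Let $\mathcal{G}$ be a sheaf of DG Lie algebras of normalized polydifferential Hochschild cochains {\em of arity $\geq 1$}, on a sheaf of algebras or of linear categories. An element of $\MC(\TS(\mathcal{G}))$ has a component of arity $2$ in $\TS^0$ and a component of arity $1$ in $\TS^1$. The first is a family of deformed products, parametrized by the simplices. The second is a flat connection along the simplices that preserves these products. The holonomy along the edges glues the products at the vertices into a sheaf on $X$. We call it the {\em deformation defined by} the MC element. Its construction commutes with passing to a full subcategory.

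\section{Contraction with a Poisson Bivector} \label{sec:hodge}

In this section $(X, \pi)$ is a smooth connected projective Poisson variety of dimension $n \geq 2$. Let $W := \TS(\Omega_X)$. This is a commutative algebra with components $W^{p,q} = \TS^q(\Omega^p_X)$, and
\[ H := \HH(W, D) = \bigoplus\nolimits_{p,q} \HH^q(X, \Omega^p_X) . \]
Let $\dd$ be the de Rham differential of $X$, let $\iota$ be contraction with $\pi$, and let $\delta := \iota\dd - \dd\iota$. The operators $\iota$ and $\delta$ are differential operators of order $\leq 2$ on $W$, and they commute with $D$ in the graded sense. Since $\pi$ is Poisson, we have $\delta^2 = 0$ and $[\iota, \delta] = 0$.

Fix a $D$-cocycle $h \in W^{1,1}$ representing the class of an ample line bundle. We denote its class in $H$ by $h$ too. Note that $\iota(h) = 0$.

\begin{lem} \label{lem:pairing}
The class $\iota(h^2) \in \HH^2(X, \OO_X)$ is zero if and only if $\iota(\sigma) = 0$ for all $\sigma \in \HH^0(X, \Omega^2_X)$.
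\end{lem}

\begin{proof}
For even $a, b \in H$ let $\{a, b\} := \iota(ab) - \iota(a) b - a\, \iota(b)$. This is a symmetric biderivation, and $\{h, h\} = \iota(h^2)$. The class $\sigma h^{n-1}$ is zero, since its form degree is $n+1$. Expanding $\{\sigma h^{n-1}, h\} = 0$ and $\iota(\sigma h^n) = 0$ gives
\begin{align*}
\{\sigma, h\}\, h^{n-1} + (n-1)\, \sigma\, \iota(h^2)\, h^{n-2} &= 0 , \\
\iota(\sigma)\, h^n + n \{\sigma, h\}\, h^{n-1} + \tbinom{n}{2}\, \sigma\, \iota(h^2)\, h^{n-2} &= 0 .
\end{align*}
Hence $\iota(\sigma)\, h^n = \binom{n}{2}\, \sigma\, \iota(h^2)\, h^{n-2}$. Here $\iota(\sigma)$ is a constant and $h^n \neq 0$. By Hard Lefschetz and Serre duality, $(\sigma, w) \mapsto \sigma w h^{n-2}$ is a perfect pairing between $\HH^0(X, \Omega^2_X)$ and $\HH^2(X, \OO_X)$. The lemma follows.
\end{proof}

We shall use the homological perturbation lemma. Fix a bigraded homotopy retraction of $(W, D)$ onto $H$. Let $P$ be an odd operator on $W[[u]]$, linear over $\C[[u]]$ and divisible by $u$, with $(D + P)^2 = 0$. Then $(W[[u]], D + P)$ is homotopy equivalent to $H[[u]]$ with a differential $P_\infty$. An operator $T$ commuting with $D + P$ transfers to an operator $T_\infty$ on $H[[u]]$.

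Both $P_\infty$ and $T_\infty$ are given by universal series in $P$, $T$ and the retraction. So if $P$ and $T$ depend polynomially on a parameter, then so does each coefficient of $P_\infty$ and $T_\infty$. The cohomology has rank $\dim H$ exactly when $P_\infty = 0$. In that case it is $H[[u]]$, and $T$ acts on it by $T_\infty$. The same holds with several variables in place of $u$.

The next lemma is well known.

\begin{lem} \label{lem:free}
The $\C[[u]]$-module $M := \HH(W[[u]], D + u\delta)$ is free of rank $\dim H$.
\end{lem}

\begin{proof}
Consider the perturbation $P := u\delta + v\dd$ over $\C[[u,v]]$. The operator $\iota$ is nilpotent, and after inverting $v$ we have
\[ e^{u\iota/v} (D + v\dd)\, e^{-u\iota/v} = D + v\dd + u\delta . \]
The cohomology of $D + v\dd$ has rank $\dim H$, by the degeneration of the Hodge to de Rham spectral sequence. Therefore $P_\infty = 0$. Now set $v = 0$.
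\end{proof}

The module $M$ is the Poisson homology of $u\pi$. Contraction acts on it, and we show that this action vanishes to all orders as soon as one class does.

\begin{thm} \label{thm:contraction}
If $\iota(h^2) = 0$ in $\HH^2(X, \OO_X)$, then $\iota$ acts as zero on $M$.
\end{thm}

\begin{proof}
Write the action of $\iota$ on $M = H[[u]]$ as $\sum_m u^m N_m$. In the perturbation series each power of $u$ comes with one factor $\delta$ and one homotopy. So $N_m$ lowers the total degree $p + q$ by $2m + 2$. Suppose the action is not zero, and let $N = N_m$ be its first nonzero coefficient.

The element $h \in W$ is even and nilpotent. Since $\delta$ and $\iota$ have order $\leq 2$,
\[ e^{-sh} \delta\, e^{sh} = \delta + s\delta_1 + s^2 \delta_2 , \qquad
e^{-sh} \iota\, e^{sh} = \iota + s\iota_1 + s^2 \iota_2 , \]
where $\delta_2$ and $\iota_2$ are multiplication operators. The latter is multiplication by $w := \frac{1}{2}\iota(h^2) \in W^{0,2}$. For $\ep \in \C$ put
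\[ P(\ep) := u(\ep^2 \delta + \ep\delta_1 + \delta_2) , \qquad
T(\ep) := \ep^2 \iota + \ep\iota_1 + \iota_2 . \]
For $\ep \neq 0$, multiplication by $e^{h/\ep}$ carries $D + P(\ep)$ to $D + \ep^2 u\delta$, and it carries $T(\ep)$ to $\ep^2 \iota$. It follows, first for $\ep \neq 0$ and then for all $\ep$ by polynomiality, that $(D + P(\ep))^2 = 0$, that $T(\ep)$ commutes with $D + P(\ep)$, and that $P(\ep)_\infty = 0$. The last assertion uses Lemma \ref{lem:free}.

For $\ep \neq 0$ the operator $T(\ep)_\infty$ is conjugate to $\ep^2 \sum_k (\ep^2 u)^k N_k$, by an automorphism of $H[[u]]$ that is congruent to $e^{h/\ep}$ modulo $u$. Hence the coefficient of $u^m$ in $T(\ep)_\infty$ is
\[ \ep^{2m+2}\, e^{-h/\ep} N e^{h/\ep} =
\sum_{j \geq 0} \frac{(-1)^j}{j!}\, \ep^{2m+2-j}\, \ad(h)^j (N) . \]
This coefficient is a polynomial in $\ep$. Its value at $\ep = 0$ is therefore a nonzero multiple of $\ad(h)^{2m+2}(N)$.

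On the other hand, by assumption $w = Dy$ for some $y \in W^{0,1}$. Multiplication operators commute in the graded sense, so
\[ [D + P(0),\, y] = [D + u\delta_2,\, y] = w = T(0) . \]
Thus $T(0)$ is null-homotopic, and $T(0)_\infty = 0$. We conclude that $\ad(h)^{2m+2}(N) = 0$.

By Hard Lefschetz, $H$ is a finite dimensional $\mathfrak{sl}_2$-module, with raising operator $h$ and weights $p + q - n$. So $\operatorname{End}(H)$ is an $\mathfrak{sl}_2$-module too, and $\ad(h)^{2m+2}$ is injective on its weight space of weight $-2m-2$. This forces $N = 0$, a contradiction.
\end{proof}

\section{Lifting Line Bundles} \label{sec:lift}

We keep the notation of Section \ref{sec:hodge}, and assume that $\iota(h^2) = 0$ in $\HH^2(X, \OO_X)$.

Consider the sheaf of rings $\OO' := \OO_X[t]$ on $X$, and the Lie algebroid
\[ \LL := \T_X[t] \oplus \OO' \cdot \partial , \qquad \partial := t \tfrac{\partial}{\partial t} . \]
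Setting $t = 0$ gives the Lie algebroid $\LL_0 = \T_X \oplus \OO_X \cdot \partial$ over $\OO_X$, in which $\partial$ acts on functions by zero. The elements of $\Dp^\LL$ are determined by their action on $\OO'$.

Let $\fd$ and $\fd_0$ be the Thom-Sullivan algebras of the normalized parts of $\Dp^\LL$ and $\Dp^{\LL_0}$. The homomorphism $\fd \to \fd_0$ is surjective, with kernel $\g := t\fd$. Let $\fc^\LL := \TS(\Cp^\LL)$.

\begin{lem} \label{lem:omega}
There is an element $\om \in \MC(\g)$ with the following properties, which are invariant under gauge equivalence.
\begin{enumerate}
\item Its first order bracket is $t\pi$.
\item The complex $\fd_\om$ has a cocycle $z$ of degree $-1$ with $z \equiv t$ modulo $\hbar$.
\item The module $\HH(\fc^\LL_\om)$ has no $\hbar$-torsion.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma$ be the two-point space with exactly one open point. A sheaf on $X \times \Sigma$ is the same as a morphism $\mathcal{F} \to \mathcal{F}_0$ of sheaves on $X$. Its cohomology is that of $\mathcal{F}$, and its restriction to the open copy of $X$ is $\mathcal{F}_0$. The morphisms $\OO' \to \OO_X$ and $\LL \to \LL_0$ thus make $X \times \Sigma$ into a ringed space with a locally free Lie algebroid. We apply Theorem \ref{thm:formality} to it.

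The bivector $\gamma := \hbar t\pi$ is an MC element. Let $\om \in \MC(\fd)$ correspond to it. Since $\gamma$ restricts to $0$ on the open copy of $X$, the image of $\om$ in $\MC(\fd_0)$ is gauge equivalent to $0$. Lift this gauge transformation to $\fd$ and apply it to $\om$. We may then assume that $\om \in \MC(\g)$.

Property (1) holds because the chain induces the HKR map on cohomology sheaves. Property (2) holds because $[\gamma, t] = 0$.

It is enough to prove (3) for the complex $\TS(\Omega^\LL)_\gamma$. Let $\theta$ be the $1$-form dual to $\partial$, so that $\dd_\LL = \dd + \theta\partial$ and $\TS(\Omega^\LL) = W[t] \oplus \theta W[t]$. Up to a sign convention that plays no role, the Lie derivative along $t\pi$ is
\[ [t\iota, \dd_\LL] = t\delta - t\theta\iota . \]
So the twisted differential is $\C[t]$-linear. It is obtained by the substitution $u = \hbar t$ from the differential $D + u\delta - u\theta\iota$ of the complex
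\[ K := W[[u]] \oplus \theta W[[u]] . \]
Up to a shift, $K$ is the mapping cone of $u\iota$. By Lemma \ref{lem:free} and Theorem \ref{thm:contraction}, $\HH(K)$ is an extension of $M$ by $M$, and it has no $u$-torsion. Thus every class in $H \oplus \theta H$ lifts to a cocycle of $K$. Substituting $u = \hbar t$ and using $\C[t]$-linearity, we see that every class in $H[t] \oplus \theta H[t]$ lifts to a cocycle of $\TS(\Omega^\LL)_\gamma$. This proves (3).
\end{proof}

Given a line bundle $L$ on $X$, let $\fa_L$ be the sheaf of $\C$-linear categories with two objects $e_0, e_1$, and with
\[ \Hom(e_i, e_j) := L^{j-i}[t] . \]
Below $\fa$ denotes either $\fa_L$, or the category with the single object $e_0$ and endomorphisms $\OO'$.

Consider the normalized Hochschild cochains of $\fa$ whose components, in local trivializations of $L$, belong to $t\Dp^\LL$. Let $\g(\fa)$ be their Thom-Sullivan algebra. Its part of arity $0$ is one copy of $\TS(t\OO')$ for each object. Let $\fc(\fa)$ be the Thom-Sullivan complex of the ordinary Hochschild chains of the categories $\fa(U)$. This is a DG $\g(\fa)$-module. For the one-object category we recover $\g$, and a module which we denote by $\fc$. Restriction to $e_0$ and inclusion of $e_0$ give maps
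\[ r : \g(\fa) \to \g , \qquad i : \fc \to \fc(\fa) . \]
The first is a DG Lie algebra homomorphism. The second is a map of modules, where $\g(\fa)$ acts on $\fc$ through $r$.

\begin{lem} \label{lem:morita}
\begin{enumerate}
\item The map $r$ is a surjective quasi-isomorphism.
\item The map $i$ comes from a quasi-isomorphism on each affine open set $U$. The resulting identification of the first Hochschild homology of $\fa(U)$ with $\Omega^1_{\OO'(U)/\C}$ sends $1_e \otimes f$ to the differential of $f$, for every object $e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Extension by zero shows surjectivity. The map $r$ comes from an $\OO_X$-linear map of complexes of quasi-coherent sheaves, so it is enough to work where $L$ is trivial. Normalization does not change cohomology. The unnormalized cochains form the diagonal of the tensor product of two cosimplicial objects: $t\Dp^\LL$, and the functions on the powers $\{e_0, e_1\}^{p+1}$. The cohomology of the second is $\C$, in degree $0$. Now apply the Eilenberg-Zilber theorem.

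(2) The module $L(U)$ is finitely generated and projective, so the inclusion of $e_0$ in $\fa(U)$ is a Morita equivalence. The last assertion can be checked locally, where the two objects are isomorphic.
\end{proof}

The next lemma says that all obstructions vanish.

\begin{lem} \label{lem:obstruction}
Let $\eta \in \MC(\g(\fa))$ be such that $r(\eta)$ is gauge equivalent to $\om$. Let $e$ be an object of $\fa$, and suppose that the arity $0$ component of $\eta$ at $e$ is
\[ \eta_e = \hbar^k o + O(\hbar^{k+1}) , \qquad o \in \TS^2(t\OO') . \]
Then $o = Dv$ for some $v \in \TS^1(t\OO')$.
\end{lem}

\begin{proof}
The arity $0$ part of the MC equation, in order $\hbar^k$, says that $Do = 0$. We have to show that the class $[o] \in \HH^2(X, \OO_X) \otimes t\C[t]$ is zero.

Consider the Hochschild $0$-chain $1_e \in \fc(\fa)$. It is killed by the untwisted differential. It is also killed by all normalized cochains of positive arity. Therefore
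\[ \dd_\eta(1_e) = \pm\, 1_e \otimes \eta_e = \hbar^k x , \qquad
x \equiv \pm\, 1_e \otimes o \mod \hbar . \]
So $x$ is a cocycle of $\fc(\fa)_\eta$ whose class is $\hbar$-torsion. There are maps of complexes
\[ \fc(\fa)_\eta \xleftarrow{\ i\ } \fc_{r(\eta)} \xrightarrow{\ \text{jets}\ } \fc^\LL_{r(\eta)} , \]
and the first is a quasi-isomorphism. By Lemma \ref{lem:omega}(3), the image of $[x]$ in the cohomology of the last complex is zero. Reducing modulo $\hbar$, we find that the class of $1_e \otimes o$ has zero image in $\HH(\fc^\LL)$.

Let us compute that image. Filter $\fc$ and $\fc(\fa)$ by the degree $q$ in $\Omega(\Delta^I)$. By Lemma \ref{lem:morita}(2) and the exactness of $\TS^q$, the map $i$ is a filtered quasi-isomorphism. So $1_e \otimes o$ is cohomologous, inside the part $q \geq 2$, to $i(y)$ for some cocycle $y$ in the part $q \geq 2$ of $\fc$. The component of $y$ with $q = 2$ represents the differential of $o$ in the first Hochschild homology. By (\ref{eqn:hkr}), the image of $[y]$ in $\HH(\TS(\Omega^\LL))$ has component $[\dd_\LL o]$ in the direct summand $\HH^2(X, \LL^\vee)$.

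Hence $[\dd_\LL o] = 0$. The coefficient of $\theta$ in this equation is $t \frac{\partial}{\partial t}[o] = 0$. As $[o]$ is a polynomial in $t$ with no constant term, it is zero.
\end{proof}

\begin{thm} \label{thm:lift}
Assume that $\iota(h^2) = 0$ in $\HH^2(X, \OO_X)$. Then $\pi$ has a quantization to which every line bundle on $X$ lifts.
\end{thm}

\begin{proof}
Step 1. In the situation of Lemma \ref{lem:obstruction}, view $v$ as a cochain of arity $0$ at the object $e$. It has degree $0$ in $\g(\fa)$. One of the gauge transformations $\exp(\pm\hbar^k v)$ makes $\eta_e$ divisible by $\hbar^{k+1}$. Repeating this for $k = 1, 2, \ldots$ gives a product of gauge transformations that converges $\hbar$-adically, and it makes $\eta_e = 0$.

Apply this to the one-object category and $\eta = \om$. We may thus assume that $\om$ has no component of arity $0$. Let $\A'$ be the deformation of $\OO'$ that it defines. From now on $\om$ and $\A'$ are fixed.

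\medskip \noindent
Step 2. Let $L$ be a line bundle. The map $r : \g(\fa_L) \to \g$ is surjective with acyclic kernel, so $\om$ lifts, order by order, to some $\eta \in \MC(\g(\fa_L))$. Apply the procedure of Step 1 at the object $e_1$. The elements $v$ lie in the kernel of $r$, so the equation $r(\eta) = \om$ is preserved.

Now $\eta$ has no component of arity $0$ at either object. It defines a deformation of $\fa_L$, in which the endomorphisms of $e_0$ are $\A'$. The morphisms from $e_0$ to $e_1$ form a right $\A'$-module $\MM'$, which is $\hbar$-adically complete, has no $\hbar$-torsion, and reduces to $L[t]$. A local generator of $L$ lifts to a basis of $\MM'$. So $\MM'$ is locally free of rank $1$.

\medskip \noindent
Step 3. Take the cocycle $z \in \TS^0(\OO')[[\hbar]]$ of Lemma \ref{lem:omega}(2). The arity $1$ part of the equation $\dd_\om z = 0$ says that $z$ is central for the deformed products. The arity $0$ part says that $z$ is parallel for the connection. Hence $z$ defines a global central section of $\A'$, congruent to $t$ modulo $\hbar$. Put
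\[ \A := \A' / (z-1)\A' . \]

On each $U_i$ we have $\A' = \OO'[[\hbar]]$ as a sheaf of $\C[[\hbar]]$-modules. The decomposition $\OO' = \OO_X \oplus (t-1)\OO'$, with $t - 1$ a nonzero divisor, gives by successive approximation
\[ \A'|_{U_i} = \OO_{U_i}[[\hbar]] \oplus (z-1)\A'|_{U_i} . \]
So $\A$ is flat and complete, and it reduces to $\OO_X$. Its first order bracket is the value of $t\pi$ at $t = 1$. Thus $\A$ is a quantization of $\pi$, and for each $L$ the module $\MM' \otimes_{\A'} \A$ is a lift of $L$.
\end{proof}

\section{Projective Quantizations} \label{sec:proj}

The converse of Theorem \ref{thm:lift} is a first order calculation, of a kind that goes back to \cite{To}.

\begin{lem} \label{lem:converse}
Let $L$ be a line bundle with class $h$. If $L$ and $L^2$ both lift to some quantization of $\pi$ modulo $\hbar^2$, then $\iota(h^2) = 0$ in $\HH^2(X, \OO_X)$.
\end{lem}

\begin{proof}
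Take an affine covering that trivializes $L$, with transition functions $g_{ij}$. By the HKR theorem, the quantization is isomorphic on each chart to $\OO_X[\hbar]/(\hbar^2)$ with the product $fg + \frac{\hbar}{2}\{f, g\}$. The gluing maps have the form $1 + \hbar v_{ij}$, for vector fields $v_{ij}$.

A lift of $L^m$ has transition elements that are written as $g_{ij}^m (1 + \hbar a_{ij})$ in the chart $i$. The coefficient of $\hbar$ in their cocycle condition is
\[ (a_{ij} + a_{jk} - a_{ik}) + m\, \frac{v_{ij}(g_{jk})}{g_{jk}} +
\frac{m^2}{2}\, \frac{\{g_{ij}, g_{jk}\}}{g_{ij}\, g_{jk}} = 0 . \]
Comparing $m = 1$ and $m = 2$, we see that the cocycle $\{g_{ij}, g_{jk}\} / (g_{ij} g_{jk})$ is a coboundary. Its class is a nonzero multiple of $\iota(h^2)$.
\end{proof}

\begin{thm} \label{thm:main}
For a smooth connected projective Poisson variety, conditions \textup{(i)--(iv)} of Theorem \textup{\ref{thm:A}} are equivalent.
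\end{thm}

\begin{proof}
If $\dim X \leq 1$ then $\pi = 0$, and all the conditions hold. Otherwise, (i) implies (ii) by Lemma \ref{lem:pairing} and Theorem \ref{thm:lift}. The implications (ii) $\Rightarrow$ (iii) $\Rightarrow$ (iv) are immediate. Lemmas \ref{lem:converse} and \ref{lem:pairing} show that (iv) implies (i).
\end{proof}

\begin{cor} \label{cor:zero}
Let $(X, \pi)$ be a smooth connected projective Poisson variety.
\begin{enumerate}
\item If $\pi$ vanishes at some point, then it has a projective quantization.
\item If $\pi$ is tangent to a smooth closed subvariety $Z$ of positive dimension, and is nondegenerate on $Z$, then it has no projective quantization.
\end{enumerate}
\end{cor}

\begin{proof}
In case (1) the constant functions $\langle \pi, \sigma \rangle$ have a zero. In case (2), Lemma \ref{lem:pairing} applied to the symplectic form of $Z$ shows that $\iota(h^2)|_Z \neq 0$. So $\iota(h^2) \neq 0$, and condition (i) fails.
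\end{proof}

We now construct the coordinate algebra. Let $\A$ be a projective quantization. Replacing the ample bundle $L$ by a power, we may assume that $\HH^1(X, L^m) = 0$ for $m \geq 1$. Choose lifts $\MM_i$ of $L^{-i}$ for $i \in \Z$, and put
\[ B := \bigoplus\nolimits_{i \leq j} B_{ij} , \qquad B_{ij} := \Hom_\A(\MM_j, \MM_i) . \]
Composition makes $B$ into a $\Z$-algebra over $\C[[\hbar]]$.

\begin{prop} \label{prop:Z}
Each $B_{ij}$ is a finite free $\C[[\hbar]]$-module, and
\[ B_{ij}/\hbar B_{ij} = \HH^0(X, L^{j-i}) . \]
Each row and each column of $B$ is a noetherian graded $B$-module. Consequently $B[\hbar^{-1}]$ is a noetherian $\Z$-algebra over $\C((\hbar))$, with the Hilbert function of $(X, L)$.
\end{prop}

\begin{proof}
The sheaf of homomorphisms from $\MM_j$ to $\MM_i$ is complete, has no $\hbar$-torsion, and reduces to $L^{j-i}$. Every global section of $L^{j-i}$ lifts to it: for $j > i$ because $\HH^1(X, L^{j-i}) = 0$, and for $j = i$ because the identity lifts. This gives the first assertion.

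Let $N$ be a graded submodule of a row or of a column. The leading terms in $\hbar$ of its elements form a homogeneous ideal of the noetherian ring $\bigoplus_{m \geq 0} \HH^0(X, L^m)[\hbar]$. Choose finitely many homogeneous elements of $N$ whose leading terms generate this ideal. The submodule they generate is $\hbar$-adically dense in each component of $N$. It is also closed there, since $B_{ij}$ is finite over $\C[[\hbar]]$. So these elements generate $N$.
\end{proof}

\begin{exa}
Let $C$ be a curve of genus $g \geq 2$, and let $S$ be the ruled surface that compactifies its cotangent bundle. The canonical Poisson structure extends to $S$ and vanishes along the section at infinity. For $m \geq 2$ the Hilbert scheme $X$ of $m$ points on $S$ inherits a generically symplectic Poisson structure \cite{Bo}. Here $\HH^2(X, \OO_X)$ has dimension $\binom{g}{2}$, so it is not zero. The bivector vanishes at any set of $m$ distinct points at infinity. By Corollary \ref{cor:zero}(1) it has a projective quantization.
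\end{exa}

\begin{rem}
The algebra $B$ is a $\Z$-algebra, and we do not claim that it comes from a graded ring. A graded ring would require $\pi$ to lift to a homogeneous bracket on the cone over $X$. Nor do we claim convergence in $\hbar$. Concerning the case where condition (i) fails, see \cite{DPPT}, where global $2$-forms are used to split off symplectic factors.
\end{rem}

\section{Untwisted Formality -- Proper Varieties} \label{sec:proper}

In this section $X$ is any smooth proper variety, and the Lie algebroid is $\T_X$. Let $\ft := \TS(\Tp)$, and let $\fd$ now denote the Thom-Sullivan algebra of the normalized part of $\Dp$. Let $\ft^+$ and $\fd^+$ be the subalgebras of arity $\geq 1$. As complexes,
\[ \ft = \TS(\OO_X)[1] \oplus \ft^+ , \qquad \fd = \TS(\OO_X)[1] \oplus \fd^+ . \]

By Hodge theory \cite{De}, the map from de Rham cohomology to $\HH(X, \OO_X)$ is surjective. So we can choose a graded subspace $E \subset \TS(\Omega_X)$, consisting of $(D + \dd)$-cocycles, such that taking the $0$-form component $b \mapsto b^0$ induces an isomorphism $E \cong \HH(X, \OO_X)$. We view $E[1]$ as an abelian DG Lie algebra with zero differential.

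\begin{lem} \label{lem:bfield}
There is an $\Linf$ morphism $\Phi : E[1] \times \ft \to \ft$ with first Taylor coefficient $(b, \gamma) \mapsto b^0 + \gamma$.
\end{lem}

\begin{proof}
The bar construction of a DG Lie algebra is the union of its finite dimensional DG subcoalgebras. So an $\Linf$ morphism is the same as a map on MC elements with coefficients in $\m$ that is natural in the finite dimensional nilpotent commutative DG algebra $\m$. We construct such a map.

Work over one set $U_I$, with coefficients in $\Lambda := (\C \oplus \m) \otimes \Omega(\Delta^I)$. Denote the differential of $\Lambda$ by $D$, and give $p$-vector fields degree $p$. The data are a form $b$ and a polyvector field $\gamma$, both of total degree $2$ and with coefficients in the ideal generated by $\m$. The form satisfies $(D + \dd) b = 0$.

Let $\gamma^\sharp : \Lambda \otimes \Omega_X \to \Lambda \otimes \bw \T_X$ be the homomorphism of $\Lambda \otimes \OO_X$-algebras with $\gamma^\sharp(\dd f) = [\gamma, f]$. Put $F_\gamma := D\gamma + \frac{1}{2}[\gamma, \gamma]$. The operator
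\[ K_\gamma := (D + [\gamma, -]) \circ \gamma^\sharp - \gamma^\sharp \circ (D + \dd) \]
is a derivation along $\gamma^\sharp$. It vanishes on $\Lambda \otimes \OO_X$, and $K_\gamma(\dd f) = [F_\gamma, f]$. In particular it depends linearly on $F_\gamma$.

By nilpotence, the differential equation $\gamma'(s) = \gamma(s)^\sharp(b)$ has a unique polynomial solution with $\gamma(0) = \gamma$. Along this solution
\[ \tfrac{\dd}{\dd s} F_{\gamma(s)} = (D + [\gamma(s), -])\, \gamma(s)^\sharp(b) = K_{\gamma(s)}(b) . \]
If $F_{\gamma(s)}$ has coefficients in $\m^k$, then the right side has coefficients in $\m^{k+1}$. So $F_{\gamma(0)} = 0$ implies $F_{\gamma(s)} = 0$, by induction on $k$.

The map $(b, \gamma) \mapsto \gamma(1)$ is natural in $\Lambda$ and in the open set. Hence it is defined on Thom-Sullivan complexes, and it preserves MC elements. When $\m^2 = 0$ it equals $b^0 + \gamma$.
\end{proof}

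\begin{thm} \label{thm:split}
Let $X$ be a smooth proper variety.
\begin{enumerate}
\item There is an $\Linf$ quasi-isomorphism $\fd^+ \to \ft^+$. Moreover, $\fd$ is $\Linf$ quasi-isomorphic to the product of $\fd^+$ with the abelian DG Lie algebra $\HH(X, \OO_X)[1]$.
\item For every parameter algebra $R$, this induces a bijection between the isomorphism classes of associative $R$-deformations of $\OO_X$ and those of Poisson $R$-deformations of $\OO_X$. The bijection is natural in $R$ and preserves first order brackets.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Recall that $\Linf$ quasi-isomorphisms have quasi-inverses \cite{Ko1}. So Theorem \ref{thm:formality} gives an $\Linf$ quasi-isomorphism $F : \fd \to \ft$. The sheaf $\OO_X[1]$ is the lowest cohomology sheaf on both sides, and the HKR map is the identity on it. Therefore $F$ induces the identity on the summand $\HH(X, \OO_X)[1]$.

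By the choice of $E$, the morphism $\Phi$ of Lemma \ref{lem:bfield} restricts to an $\Linf$ quasi-isomorphism $E[1] \times \ft^+ \to \ft$. Let $\Psi$ be a quasi-inverse, and consider the composition
\[ G : \fd^+ \to \fd \xrightarrow{\ F\ } \ft \xrightarrow{\ \Psi\ } E[1] \times \ft^+ \to \ft^+ . \]
On cohomology it is the composite isomorphism
\[ \HH(\fd^+) \cong \HH(\fd) / \HH(X, \OO_X)[1] \cong \HH(\ft) / \HH(X, \OO_X)[1] \cong \HH(\ft^+) . \]
So $G$ is a quasi-isomorphism. The product decomposition follows from $\Psi \circ F$ and $G$.

\medskip \noindent
(2) By \cite[Theorem 0.6]{Ye1}, the morphism $G$ gives a bijection on gauge classes of MC elements over $R$, and it is natural in $R$. It preserves first order brackets, because $G$ is compatible with the projections of $\HH^1$ to $\HH^0(X, \bw^2 \T_X)$. It remains to identify these gauge classes with isomorphism classes of deformations.

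On an affine open set $U$, the groupoid of associative (resp.\ Poisson) $R$-deformations of $\OO_U$ is equivalent to the Deligne groupoid of the normalized polydifferential operators (resp.\ the polyvector fields) of arity $\geq 1$ on $U$; see \cite{Ye4}. Sheaves glue, so the groupoid of deformations of $\OO_X$ is equivalent to the groupoid of descent data for these Deligne groupoids.

For artinian $R$, the theorem of \cite{Hi} says that holonomy is an equivalence from the Deligne groupoid of $\fd^+$ (resp.\ $\ft^+$) to this descent groupoid. It applies because the algebras are concentrated in nonnegative degrees. For general $R$, with maximal ideal $\m$, both groupoids are the inverse limits of their versions over the rings $R/\m^j$. In both towers isomorphisms lift along the transition functors, since the maps of gauge groups are surjective. A levelwise equivalence of such towers induces an equivalence of the limits.
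\end{proof}

\begin{rem}
Applying part (2) to the Poisson deformation $(\OO_X[[\hbar]], \hbar\pi)$ quantizes every Poisson structure on a smooth proper variety by a sheaf of algebras. When $X$ is projective, Theorem \ref{thm:main} says for which $\pi$ the sheaf can be chosen to have a homogeneous coordinate algebra.
\end{rem}

\end{document}
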